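# The Continuous Time Limit of Repeated Games with Public Monitoring

Claude

*Autonomous unpublished manuscript*

**Abstract**

Continuous time games are widely used in place of repeated games with short periods. We prove that this is justified for equilibrium payoffs. Consider any finite game, with any number of players, monitored through the drift of a Brownian signal. As periods shrink, the set of pure-strategy perfect public equilibrium payoffs converges to its continuous time counterpart, at all but countably many of the discount rates for which the latter has nonempty interior. With two players, the interiority condition is unnecessary. The limit is characterized by a partial differential equation. The equilibria are exact, and no identifiability or genericity condition is imposed.

# 1 Introduction

Many long-run relationships combine frequent decisions with noisy feedback. Partners in a firm, for example, choose their effort every day but see only a volatile stream of revenue. The natural model is a repeated game with short periods, whose equilibria are hard to describe. Sannikov (2007) showed that, with two players, the corresponding continuous time game is far more tractable: the boundary of its equilibrium payoff set solves an ordinary differential equation.

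This leaves a basic question. At a fixed discount rate, is the continuous time payoff set the limit of the discrete time ones? The answer is not obvious, since equilibrium sets can shrink abruptly under small perturbations. To our knowledge, the question has remained open even for two players. Nor has Sannikov's characterization been extended to general games with more players.

In this paper, we prove convergence and characterize the limit for any number of players. We build on the idea that Adusumilli, Geiecke and Schilter (2024) use to study dynamic treatment allocation. They view a discrete Bellman recursion as a monotone approximation scheme for a Partial Differential Equation (PDE). Since the PDE has only a viscosity solution, they replace that solution by its sup-convolution, an upper envelope of paraboloids. The envelope obeys a one-sided Taylor inequality, so it can be inserted into the recursion, and discounting absorbs the error.

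We apply this idea to the set-valued recursion of Abreu, Pearce and Stacchetti (1990). Three new difficulties arise.

First, our PDE is of second order, so each paraboloid must have the right curvature. We show that, after an arbitrarily small reduction in the discount rate, finitely many suitable paraboloids are enough.

Second, the PDE is discontinuous. An action profile may be enforceable along one hyperplane but not along nearby ones, and the usual remedy is to assume that different players' deviations can be told apart. We instead show that the discontinuities have a polyhedral structure, and prove a comparison argument that respects it.

Third, incentive constraints must hold exactly. Keeping continuation values inside a curved set requires quadratic corrections, which can upset a player's indifference. We show how to allocate these corrections among the players so that no incentive is reversed.

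## 1.1 Related Literature

The closest work is Sannikov (2007), which treats two players under pairwise identifiability and a further regularity condition. Bernard (2024) adds Poisson signals to the two-player model. Bernard and Frei (2016) prove a continuous time folk theorem for any number of players.

The effect of frequent actions in discrete time was first studied by Abreu, Milgrom and Pearce (1991). Fudenberg and Levine (2007, 2009) analyze limits with a single long-run player, and Sannikov and Skrzypacz (2007) show that collusion can collapse. Sannikov and Skrzypacz (2010) give two-player bounds that do not depend on the discount rate, and relate them to the limit of patient players. Staudigl and Steg (2017) study weak limits of discrete time play, which leads them to correlated strategies. Our contribution is to identify the limit of exact equilibrium payoffs at a fixed discount rate.

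For agency problems, convergence results are due to Hellwig and Schmidt (2002), Biais et al. (2007), and Sadzik and Stacchetti (2015). Soner and Touzi (2002) connect stochastic reachability with curvature equations. Feinstein, Rudloff and Zhang (2022) describe payoff sets of differential games through approximate equilibria.

Several of our tools have known sources. The monotone scheme method goes back to Barles and Souganidis (1991). Our use of multipliers follows Marcet and Marimon (2019), and enforcement along tangent hyperplanes is due to Fudenberg, Levine and Maskin (1994). The construction from paraboloids is a form of Perron's method (Ishii, 1987; Sîrbu, 2015). The contact estimate adapts the rolling arguments of McMullen (1974) and Schütt and Werner (1990), and plays the role of the lemma of Jensen (1988). Working one stratum at a time is familiar from first order control problems (Barles and Chasseigne, 2015).

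# 2 Setup

There are $N\ge2$ players with finite action sets $A_i$. Let $A=\prod_iA_i$. Flow payoffs are given by $g:A\to\mathbb R^N$ and are discounted at rate $r>0$. Players observe the public signal
$$dY_t=\mu(a_t)\,dt+dZ_t,$$
where $\mu:A\to\mathbb R^d$ and $Z$ is a standard Brownian motion. We place no restrictions on $g$ or $\mu$. As in Sannikov (2007), strategies are pure and public, and public randomization is available. Equilibrium means perfect public equilibrium.

***Enforceability.*** For a deviation by player $i$ from profile $a$ to action $b$, write
$$v_{ib}=g_i(b,a_{-i})-g_i(a),\qquad e_{ib}=\mu(b,a_{-i})-\mu(a).$$
An $N\times d$ matrix $\beta$ with rows $\beta_i$ enforces $a$ if it lies in
$$P(a)=\{\beta:\ v_{ib}+\beta_i\cdot e_{ib}\le0\ \text{ for all }i,b\}.\tag{1}$$
This set is a product of polyhedra $P_i(a)$, one for each player.

***The game with period length $\Delta$.*** Actions are held fixed within each period, after which the increment of $Y$ is observed. The discount factor is $\delta=e^{-r\Delta}$. Let $\mathcal E_\Delta(r)$ be the set of average discounted equilibrium payoffs.

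A payoff $w$ is *generated* by a set $K$ if there are a profile $a$ and a Borel function $w'$ of the increment, with values in $K$, such that
$$w=(1-\delta)g(a)+\delta E_a[w'],\qquad (1-\delta)v_{ib}+\delta\big(E_{(b,a_{-i})}[w_i']-E_a[w_i']\big)\le0\quad\forall i,b.\tag{2}$$
Every point of $\mathcal E_\Delta(r)$ is an average of points generated by $\mathcal E_\Delta(r)$. Conversely, suppose every point of a bounded set $K$ is, in a measurable way, an average of points generated by $K$. Then $K\subseteq\mathcal E_\Delta(r)$ (Abreu, Pearce and Stacchetti, 1990).

***The game in continuous time.*** We use the standard weak formulation. The filtered probability space is part of the equilibrium, actions are progressively measurable, and deviations change the measure through Girsanov's theorem.

The continuation value $w_t=E[\int_t^\infty re^{-r(s-t)}g(a_s)ds\mid\mathcal F_t]$ satisfies
$$dw_t=r(w_t-g(a_t))\,dt+r\beta_t\,dZ_t+dM_t,\tag{3}$$
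where the martingale $M$ is orthogonal to $Z$ and represents public randomization. Any bounded solution of (3) is the continuation value, because $e^{-rt}w_t+\int_0^tre^{-rs}g(a_s)ds$ is then a bounded martingale.

The profile is an equilibrium if and only if $\beta_t\in P(a_t)$ almost everywhere (Sannikov, 2007; Bernard and Frei, 2016). Let $\mathcal E(r)$ be the set of equilibrium payoffs $E[w_0]$.

# 3 Continuous Time Approximation

We describe a compact convex set $W$ by its support function $h_W(\lambda)=\max_{w\in W}\lambda\cdot w$. For positive definite $X$, define
$$F_r(\lambda,X)=\max_{a\in A,\ \beta\in P(a)}\Big\{\lambda\cdot g(a)-\frac r2\operatorname{tr}(\beta^\intercal X^{-1}\beta)\Big\},\tag{4}$$
with $\max\emptyset=-\infty$. The relevant PDE is
$$h(\lambda)=F_r\big(\lambda,D^2h(\lambda)\big).\tag{5}$$

## 3.1 Informal Derivation of PDE (5)

This subsection is only for intuition. Suppose that the payoff set is $\{\psi\le0\}$ near a boundary point $w$, where $\psi$ has gradient $\lambda$ and Hessian $H$. The process (3) cannot leave the set. By Itô's formula, this requires $\lambda^\intercal\beta=0$ and
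$$\lambda\cdot(w-g(a))+\frac r2\operatorname{tr}(\beta^\intercal H\beta)\le0.\tag{6}$$
Now $h(\lambda)=\lambda\cdot w$, and $D^2h(\lambda)$ is the inverse of $H$ on the tangent space. So (6) says that $h\le F_r$. The singularity of $D^2h(\lambda)$ in the direction $\lambda$ encodes the constraint $\lambda^\intercal\beta=0$. With two players, the case of equality is Sannikov's optimality equation.

## 3.2 Formal Properties of PDE (5)

Payoff sets can have corners and flat faces, so we work with viscosity subsolutions.

**Definition 1.** *A compact convex set $W$ is $r$-viable if $h_W(\lambda)\le F_r(\lambda,X)$ whenever $X$ is positive definite and, for some $p$ and all small $u$,*
$$h_W(\lambda+u)\le h_W(\lambda)+p\cdot u+\tfrac12u^\intercal Xu.\tag{7}$$
*The empty set is viable by convention.*

**Lemma 1.** *There is a largest $r$-viable set, $\mathcal V(r)$. It is nonincreasing in $r$.*

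# 4 Convergence of Equilibrium Payoffs

Our first theorem places both equilibrium sets between the same bounds.

**Theorem 1.** *For every game and every $r>0$:*

*(i) $\mathcal V(r)$ contains $\mathcal E(r)$. It also contains every Hausdorff limit of the sets $\mathcal E_\Delta(r)$ along a sequence $\Delta\to0$.*

*(ii) If $r'>r$, every compact subset of the interior of $\mathcal V(r')$ is contained in $\mathcal E(r)$, and in $\mathcal E_\Delta(r)$ for all small $\Delta$.*

Let $\mathcal R$ be the set of rates at which the volume of $\mathcal V(r)$ is discontinuous. It is countable by Lemma 1.

**Theorem 2.** *Suppose that $r\notin\mathcal R$ and that $\mathcal V(r)$ has nonempty interior, as it does whenever $\mathcal E(r)$ has nonempty interior. Then the closure of $\mathcal E(r)$ is $\mathcal V(r)$, and*
$$\mathcal E_\Delta(r)\to\mathcal E(r)\quad\text{in Hausdorff distance as }\Delta\to0.$$
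*If $N=2$, these conclusions hold for every $r\notin\mathcal R$. Convergence to the empty set means that $\mathcal E_\Delta(r)$ is eventually empty.*

## 4.1 Regularization by Paraboloids

The main work lies in Theorem 1(ii). Take a point $x_0$, a unit vector $\nu$, a height $\rho>0$, and a positive semidefinite matrix $H$ with kernel $\mathbb R\nu$. These define a *cap*
$$Q=\{x:\psi(x)\le0,\ \nu\cdot(x-x_0)\ge-\rho\},\qquad \psi(x)=\nu\cdot(x-x_0)+\tfrac12(x-x_0)^\intercal H(x-x_0).\tag{8}$$
Its *tip* is $x_0$, and its *base* is the part where $\nu\cdot(x-x_0)=-\rho$. Note that $\nu\cdot\nabla\psi\equiv1$.

Call a deviation from $a$ *tied* if its constraint in (1) holds with equality on all of $P(a)$. Let $\mathcal T_i(a)$ be the span of the vectors $e_{ib}$ over player $i$'s tied deviations. Let $C_*=C_0+d$, where $C_0$ is the constant of Lemma C.1 and depends only on $\mu$.

**Definition 2.** *A cap is sustainable at rate $r$ if there are $\kappa_0>0$ and bounded Borel functions $(a,\beta,B_1,\dots,B_N)$ of $\lambda$, with each $B_i$ a symmetric $d\times d$ matrix, such that for all $x\in Q$ and $\lambda=\nabla\psi(x)$:*

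*(i) $\beta\in P(a)$ and $\lambda^\intercal\beta=0$;*

*(ii) $e^\intercal B_ie=0$ for all $i$ and all $e\in\mathcal T_i(a)$;*

*(iii) with $\|\cdot\|$ the operator norm,*
$$\lambda\cdot(x-g(a))+\frac r2\Big[\operatorname{tr}(\beta^\intercal H\beta)+C_*\Big\|\beta^\intercal H\beta-\sum_i\lambda_iB_i\Big\|\Big]\le-\kappa_0.\tag{9}$$

*A cap body is the convex hull $K$ of finitely many sustainable caps, all of whose bases lie in the interior of $K$.*

The matrix $B_i$ is player $i$'s share of the quadratic correction. Theorem 1(ii) follows from the next two results.

**Proposition 1.** *If $W$ is $r'$-viable and $r<r'$, every compact subset of the interior of $W$ lies in the interior of a cap body for rate $r$.*

**Proposition 2.** *The interior of a cap body for rate $r$ is contained in $\mathcal E(r)$, and in $\mathcal E_\Delta(r)$ for all small $\Delta$.*

# 5 Application

Consider two partners who choose $a_i\in\{0,1\}$ and earn $g_i=5a_{-i}-a_i$. They observe only relative performance, so that $\mu=a_1-a_2$.

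Pairwise identifiability fails in this game. The profile $(0,1)$ requires $\beta_1\le1$ and $\beta_2\le-1$. For positive weights $\lambda$, it can therefore be enforced with $\lambda^\intercal\beta=0$ exactly when $\lambda_2\le\lambda_1$. This is a discontinuity of the kind described in the introduction.

Let $W$ be the disc with center $(1,1)$ and radius $0.4$, and let $\lambda$ be a unit normal.

- If $-2\lambda_1\le\lambda_2\le\lambda_1$, use $a=(0,1)$ and $\beta=(\lambda_2/\lambda_1,-1)^\intercal$. Then $\lambda\cdot g(a)-h_W(\lambda)\ge\sqrt2-0.4>1$, while the curvature term in (6) is at most $6.25r$.
- In the mirror image directions, use $a=(1,0)$.
- In all other directions $h_W(\lambda)<0$, so $a=(0,0)$ and $\beta=0$ suffice.

Hence $W$ is viable for $r\le0.16$. For $r<0.16$, every payoff in the open disc is attained by an exact equilibrium in continuous time, and in discrete time once periods are short enough.

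## 5.1 Limitations and Possible Extensions

Our results concern pure strategies and Brownian signals, and we obtain no rate of convergence. For $N\ge3$, we prove only Theorem 1(i) when $\mathcal V(r)$ has empty interior.

We also do not determine the limit at rates in $\mathcal R$. No answer there can be robust. If the volume drops immediately after $r$, Theorem 1 shows that rates $r_\Delta\to r$ converging slowly from the two sides give different limits.

# 6 Conclusion

We have shown that continuous time games correctly predict the equilibrium payoffs of repeated games with frequent actions, under the conditions of Theorem 2. Both sets are described by the largest convex, positively homogeneous viscosity subsolution of one PDE. The proof replaces that subsolution by finitely many paraboloids, from which exact equilibria can be built in either model.

# A Proofs

We use three standard results.

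**(F1)** Almost every boundary point of a convex body is *regular*, meaning that it has a unique unit outer normal. At almost every boundary point, the boundary also has a second order Taylor expansion. This is Alexandrov's theorem (Schneider, 2014, Chapter 2).

**(F2)** Suppose a polyhedron $P$ meets the subspace $\{\beta:\nu^\intercal\beta=0\}$. Then there is a constant $C$ such that every $\beta\in P$ is within $C|\nu^\intercal\beta|$ of the intersection (Hoffman, 1952).

**(F3)** A stochastic differential equation with bounded Borel coefficients and uniformly positive definite covariance has a weak solution from every initial point (Krylov, 1980, Section 2.6).

For matrices, $|\cdot|$ and $\langle\cdot,\cdot\rangle$ denote the Frobenius norm and inner product. The lemmas in Appendices B and C are proved independently of this appendix.

## A.1 Proof of Lemma 1

Let $w\neq0$ be a point of maximal norm in a viable set $W$. Then $h_W(\lambda)\le|w||\lambda|$, with equality at $\lambda=w$. Viability gives $|w|\le\max_a|g(a)|$.

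Let $h$ be the supremum of the support functions of all nonempty viable sets, assuming there is one. Suppose $h$ satisfies (7) at $\lambda$. Let $\phi$ be the quadratic on the right side, with $X$ replaced by $X+\kappa I$ for some $\kappa>0$.

Choose viable sets $W_n$ with $h_{W_n}(\lambda)\to h(\lambda)$. Then $h_{W_n}-\phi$ has local maxima at points $\lambda_n\to\lambda$, and $h_{W_n}(\lambda_n)\to h(\lambda)$. Continuity of $F_r$ gives $h(\lambda)\le F_r(\lambda,X+\kappa I)$. Letting $\kappa\to0$ shows that $h$ is the support function of a viable set.

Monotonicity holds because $F_r$ is nonincreasing in $r$. ∎

## A.2 Proof of Theorem 1(i)

For multipliers $\gamma_{ib}\ge0$, let $c_a=-\sum_{i,b}\gamma_{ib}v_{ib}$, and let $\sigma_a$ be the matrix with rows $-\sum_b\gamma_{ib}e_{ib}$. Every $\beta\in P(a)$ satisfies $c_a+\langle\sigma_a,\beta\rangle\ge0$. Quadratic programming duality gives
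$$\max_{\beta\in P(a)}-\frac r2\operatorname{tr}(\beta^\intercal X^{-1}\beta)=\inf_{\gamma\ge0}\Big\{c_a+\frac1{2r}\operatorname{tr}(\sigma_a^\intercal X\sigma_a)\Big\}.$$
If $P(a)$ is empty, both sides are $-\infty$ by Farkas' lemma. To prove viability, it therefore suffices to fix arbitrary multipliers for each $a$ and show that (7) implies
$$h(\lambda)\le G(\lambda):=\max_a\Big\{\lambda\cdot g(a)+c_a+\frac1{2r}\operatorname{tr}(\sigma_a^\intercal X\sigma_a)\Big\}.\tag{10}$$
By continuity in $X$, we may assume that (7) is strict for small $u\ne0$.

*Discrete time.* Let $h_\Delta$ be the support function of $\mathcal E_\Delta(r)$, and suppose $h_\Delta\to h$ locally uniformly along a sequence. Let $\Lambda_{ib}$ be the likelihood ratio of one period's signal under $(b,a_{-i})$ relative to $a$. Define $\zeta_i=\sum_b\gamma_{ib}(1-\Lambda_{ib})$. Adding the weighted incentive constraints in (2) to $\lambda\cdot w$ gives
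$$h_\Delta(\lambda)\le\max_a\big\{(1-\delta)(\lambda\cdot g(a)+c_a)+\delta E_a[h_\Delta(\lambda+\zeta)]\big\}\quad\text{for every }\lambda.\tag{11}$$
For Gaussian likelihood ratios,
$$E_a\zeta=0,\qquad E_a\zeta\zeta^\intercal=\Delta\sigma_a\sigma_a^\intercal+O(\Delta^2),\qquad E_a|\zeta|^3=O(\Delta^{3/2}).$$

Let $\lambda_\Delta\to\lambda$ maximize, over a fixed small ball, the difference between $h_\Delta$ and the quadratic in (7). The functions $h_\Delta$ are uniformly Lipschitz. Hence, for some $p_\Delta$ and a fixed constant $C$,
$$h_\Delta(\lambda_\Delta+u)\le h_\Delta(\lambda_\Delta)+p_\Delta\cdot u+\tfrac12u^\intercal Xu+C|u|^3\quad\text{for all }u.\tag{12}$$
Substitute (12) into (11), divide by $1-\delta$, and let $\Delta\to0$. This gives (10).

*Continuous time.* Let $h(\lambda)$ be the supremum of $\operatorname{ess\,sup}\lambda\cdot w_t$ over all equilibria and all $t$. This is the support function of a compact convex set containing $\mathcal E(r)$.

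Given an equilibrium and a time $t$, set $\lambda_s=\lambda+\int_t^s\sigma_{a_u}dZ_u$. By (3), the drift of $\lambda_s\cdot w_s$ is
$$r\lambda_s\cdot(w_s-g(a_s))+r\langle\sigma_{a_s},\beta_s\rangle\ \ge\ r\big(\lambda_s\cdot w_s-\lambda_s\cdot g(a_s)-c_{a_s}\big).$$
The local martingale terms are martingales, since $w$ is bounded and $\lambda_s$ has all moments. Therefore
$$\lambda\cdot w_t\le E\Big[\int_t^{t+\Delta}re^{-r(s-t)}\big(\lambda_s\cdot g(a_s)+c_{a_s}\big)ds+\delta h(\lambda_{t+\Delta})\,\Big|\,\mathcal F_t\Big].$$
By the analogue of (12) for $h$, the right side is at most $\delta h(\lambda)+r\Delta G(\lambda)+O(\Delta^{3/2})$. This bound is deterministic and uniform over equilibria and times. Taking the supremum on the left and letting $\Delta\to0$ gives (10). ∎

## A.3 Proof of Proposition 1

We use the cells, chains and outer jets defined in Appendix B.

**Step 1: Creating slack.** After subtracting a constant vector from $g$, we may assume that $W$ contains a ball of radius $\rho_0>0$ about the origin. Choose $\theta\in[r/r',1)$ such that $K=\theta W$ contains the given compact set. Put $\eta=(1-\theta)\rho_0/3$.

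If $(\lambda,H)$ is an outer jet of a projection $\pi K$ at $w$, then $(\lambda,\theta H)$ is an outer jet of $\pi W$ at $w/\theta$. Also, $\lambda\cdot w/\theta=h_W(\lambda)\ge\rho_0|\lambda|$. Hence the conclusion of Lemma B.2 holds for $K$ at rate $r$, with (6) improved to
$$\lambda\cdot(w-g(a))+\frac r2\operatorname{tr}(\beta^\intercal H\beta)\le-3\eta|\lambda|.\tag{13}$$

**Step 2: Adding caps.** Let $K^+$ be the closed $\eta$-neighborhood of $K$. Call a body *admissible* if it is the convex hull of $K^+$ and finitely many sustainable caps whose bases lie in its interior. We allow the case of no caps.

Admissible bodies are uniformly bounded. Indeed, a point $x$ of maximal norm lies either in $K^+$ or on the curved surface of a cap, away from its base. In the latter case $\nabla\psi(x)$ is a positive multiple of $x$, and (9) gives $|x|\le\max_a|g(a)|$.

Let $V$ be the closure of the union of all admissible bodies. The convex hull of two admissible bodies is admissible. So $V$ is convex, and every compact subset of $\operatorname{int}V$ lies in the interior of a single admissible body. It follows that
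$$\text{every sustainable cap with base in }\operatorname{int}V\text{ is contained in }V.\tag{14}$$

It suffices to show that $K^+\subseteq\operatorname{int}V$. Some admissible body then contains $K^+$ in its interior. All its extreme points lie in its caps, so it is a cap body.

Let $U=\{\xi:\xi+K\subseteq V\}$. This is a convex body containing the ball of radius $\eta$ about the origin. We suppose that $\partial U$ contains a point of norm less than $2\eta$, and contradict (14). This will prove the proposition.

**Step 3: Reduction to one cell.** For $\xi\in\partial U$, the set $\xi+K$ touches $\partial V$. Any outer normal of $V$ at a touching point is an outer normal of $U$ at $\xi$. So if $\xi$ is regular with normal $\nu'$, then
$$h_V(\nu')=\nu'\cdot\xi+h_K(\nu').\tag{15}$$

Among the regular points of $\partial U$ with norm less than $2\eta$, choose $\xi_0$ whose normal $\nu_0$ lies in a cell $S$ of maximal dimension. Let $L$ be the span of $S$, and let $\pi$ be the orthogonal projection onto $L$.

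Nearby regular points have normals close to $\nu_0$. Any vector close to $\nu_0$ lies in $S$ or in a cell of larger dimension. So all these normals lie in $S$.

Write $\hat K=\pi K$, $\hat V=\pi V$ and $\hat U=\{\xi\in L:\xi+\hat K\subseteq\hat V\}$. Boundaries and interiors of subsets of $L$ are taken relative to $L$. We claim that
$$\xi\text{ close to }\xi_0\ \text{ and }\ \pi\xi\in\hat U\quad\Longrightarrow\quad\xi\in U.\tag{16}$$

Suppose that $\xi\notin U$ is close to $\xi_0$. Since regular points are dense, some ray from $\xi$ enters $\operatorname{int}U$ through a regular point $\xi'$ close to $\xi_0$. Its normal $\nu'$ lies in $L$ and satisfies $\nu'\cdot\xi>\nu'\cdot\xi'$. By (15), $\pi\xi\notin\hat U$. This proves (16).

By (15), $\pi\xi_0\in\partial\hat U$. Since $\pi U\subseteq\hat U$, the only unit normal of $\hat U$ at this point is $\nu_0$. We can therefore choose a closed ball $O\subset L$ about $\pi\xi_0$, and a ball $D\subset L^\perp$, with the following properties:

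- $(\hat U\cap O)+D\subseteq U$, and all points of $O$ have norm less than $2\eta$.
- Every unit outer normal $\nu$ of $\hat U$ at a point of $O$ lies in $S$ and satisfies $\nu\cdot\nu_0\ge1/2$.

**Step 4: Contact sets have positive area.** For compact $F\subset L$, define
$$U_F=\{\xi\in L:\xi+F\subseteq\hat V\},\qquad\Gamma(F)=\partial\hat V\cap\big((U_F\cap O)+F\big).$$
Area means Hausdorff measure of dimension $\dim L-1$. We claim that, for some $c>0$, the area of $\Gamma(F)$ is at least $c$ for all $F$ close to $\hat K$ in Hausdorff distance.

The ball $O$ contains two congruent closed balls, one inside $\operatorname{int}\hat U$ and one disjoint from $\hat U$. For $F$ close to $\hat K$, the first lies in $U_F$ and the second is disjoint from it. Projecting along the line through their centers shows that $\partial U_F\cap O$ has area at least some $c>0$.

First let $F$ be finite, and order its points. For a regular point $\xi\in\partial U_F\cap O$ with normal $\nu'$, let $f(\xi)$ be the first maximizer of $\nu'\cdot f$ over $F$. As in (15), the point $\xi+f(\xi)$ lies in $\partial\hat V$ and has $\nu'$ as an outer normal.

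The map $\xi\mapsto\xi+f(\xi)$ translates finitely many Borel pieces into $\Gamma(F)$. Distinct pieces have distinct normals, so their images overlap only at non-regular points of $\partial\hat V$. By (F1), the map preserves area. This proves the claim for finite $F$.

If $F_n\to F$, any point lying in infinitely many $\Gamma(F_n)$ lies in $\Gamma(F)$, by compactness. Since $\partial\hat V$ has finite area, the reverse Fatou lemma extends the claim to all compact $F$ close to $\hat K$.

Now consider the bent copies
$$F_\varepsilon=\{w+\varepsilon|w|^2\nu_0:w\in\hat K\},\qquad\varepsilon=1/n.$$
Let $\Gamma^*$ be the set of points lying in infinitely many $\Gamma(F_\varepsilon)$. By the same argument, $\Gamma^*$ has positive area and is contained in $\Gamma(\hat K)$.

**Step 5: Choosing a contact point.** By Step 3, for each $x\in\Gamma(\hat K)$ there is a ball $D_x\subset L^\perp$ with $x+D_x\subseteq V$.

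Let $D_j$ run through the closed balls in $L^\perp$ with rational centers and radii, in a fixed orthonormal basis. Put
$$V_j=\{y\in L:y+D_j\subseteq V\}\subseteq\hat V.$$
If $D_j\subset\operatorname{int}D_x$, then $x\in V_j$. Taking convex combinations of $x+D_x$ with a ball inside $V$ also shows that $V_j$ has nonempty interior. (If $L=\mathbb R^N$, take $D_j=\{0\}$ and $V_j=V$.)

For each $V_j$ with nonempty interior, both $\partial V_j$ and $\partial\hat V$ have second order expansions at almost every common point. The two expansions agree at density points of the intersection.

We can therefore fix $x\in\Gamma^*$ and $j$ such that, near $x$, each of $V_j$ and $\hat V$ has the form
$$\{x+u:\ \nu\cdot u\le-\tfrac12y^\intercal Hy+o(|y|^2)\},\qquad y=u-(\nu\cdot u)\nu.\tag{17}$$
Here $H$ is positive semidefinite and vanishes on $\mathbb R\nu+L^\perp$. Since $x\in\Gamma(\hat K)$, the unit vector $\nu$ is an outer normal of $\hat U$ at a point of $O$. So $\nu\in S$ and $\nu\cdot\nu_0\ge1/2$.

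**Step 6: Finding incentives at the contact point.** We claim that for every chain from $S$, there are an adapted profile $a$ and $\beta\in P(a)$ with
$$\nu^\intercal\beta=0,\qquad\nu\cdot(x-g(a))+\frac r2\operatorname{tr}(\beta^\intercal H\beta)\le-\eta/2.\tag{18}$$

For arbitrarily small $\varepsilon$, we have $x=\xi+w+\varepsilon|w|^2\nu_0$, where $\xi\in O$, $w\in\hat K$ and $\xi+F_\varepsilon\subseteq\hat V$. Let $J=I+2\varepsilon\nu_0w^\intercal$. If $w+z\in\hat K$, then $x+Jz+\varepsilon|z|^2\nu_0\in\hat V$. By (17), the pair
$$\lambda_\varepsilon=J^\intercal\nu,\qquad H_\varepsilon=J^\intercal HJ+2\varepsilon(\nu\cdot\nu_0)\pi$$
is an outer jet of $\hat K$ at $w$. Moreover, $\lambda_\varepsilon=\nu+O(\varepsilon)$ lies in $L$, and hence in $S$ for small $\varepsilon$.

By (13), there are an adapted profile $a$ and $\tilde\beta\in P(a)$ with $\nu^\intercal J\tilde\beta=0$ and
$$\lambda_\varepsilon\cdot(w-g(a))+\frac r2|H^{1/2}J\tilde\beta|^2+\frac{r\varepsilon}2|\pi\tilde\beta|^2\le-3\eta|\lambda_\varepsilon|.$$
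Thus $|H^{1/2}J\tilde\beta|=O(1)$ and $|\pi\tilde\beta|=O(\varepsilon^{-1/2})$. Since $w\in L$, it follows that $|J\tilde\beta-\tilde\beta|=O(\sqrt\varepsilon)$. In particular, $|\nu^\intercal\tilde\beta|=O(\sqrt\varepsilon)$.

The profile $a$ is adapted and $\nu\in S$, so $P(a)$ meets $\{\nu^\intercal\beta=0\}$. By (F2), the intersection contains a matrix $\beta$ with $|\beta-J\tilde\beta|=O(\sqrt\varepsilon)$. Finally, $\nu\cdot(x-w)\le2\eta+O(\varepsilon)$. Taking $\varepsilon$ small gives (18).

**Step 7: A new cap.** There are finitely many chains. For each, fix $(a,\beta)$ as in (18). Lemma B.4 gives matrices $B_i$ that satisfy Definition 2(ii) and $\sum_i\nu_iB_i=\beta^\intercal H\beta$.

Lemma B.3 assigns to each $\lambda$ near $\nu$ a chain and a uniformly bounded matrix $\beta(\lambda)$ satisfying Definition 2(i). At $\lambda$, we use the profile and the matrices $B_i$ of that chain. As $\lambda\to\nu$, the difference between $\beta(\lambda)^\intercal H\beta(\lambda)$ and that chain's $\beta^\intercal H\beta$ tends to zero.

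Let $\bar x$ be $x$ plus the center of $D_j$, and let $H_\kappa=H+\kappa(I-\nu\nu^\intercal)$. Use $H_\kappa$ in (9). For points near $\bar x$ and $\lambda$ near $\nu$, the left side is at most $-\eta/2+O(\kappa)+o(1)$. Fix $\kappa>0$ small. Then every sufficiently low cap with axis $\nu$, matrix $H_\kappa$ and tip close to $\bar x$ is sustainable.

Take such a cap with tip $\bar x$. Since $\kappa>0$, expansion (17) for $V_j$ shows that its base lies in $\operatorname{int}V_j+\operatorname{int}D_j\subseteq\operatorname{int}V$ once the height is small enough.

Translate this cap slightly in the direction $\nu$. It remains sustainable, and its base remains in $\operatorname{int}V$. Its tip leaves $V$, because $\nu\cdot\bar x=h_V(\nu)$. This contradicts (14). ∎

## A.4 Proof of Proposition 2

Let $K$ be a cap body. The compact set of points of $\partial K$ that lie in its caps has convex hull $K$. Choose a countable dense subset $\mathcal X$ of this set, and assign to each $x\in\mathcal X$ a cap containing it. Then $\psi(x)=0$, and $x$ is more than a fixed distance $c>0$ from the hyperplane containing that cap's base.

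Every point of $\operatorname{int}K$ lies in a simplex with vertices in $\mathcal X$. Choosing the first such simplex in a fixed enumeration gives a measurable public lottery over $\mathcal X$ with the required mean.

*Discrete time.* It suffices to generate each $x\in\mathcal X$ by $\operatorname{int}K$. Let $\lambda=\nabla\psi(x)$, take $(a,\beta,B_i)$ from Definition 2, and write
$$\bar B=\sum_i\lambda_iB_i,\qquad\varrho=\|\beta^\intercal H\beta-\bar B\|,\qquad\tau=(1-\delta)/\delta=r\Delta+O(\Delta^2).$$
Fix a matrix $\beta^*$, depending only on $a$, in the relative interior of $P(a)$. It satisfies every constraint that is not tied strictly. Set $\beta^\Delta=(1-\Delta^{4/5})\beta+\Delta^{4/5}\beta^*$.

Evaluate the functions $T,\Sigma,R$ of Lemma C.1 at the standardized increment $(Y_\Delta-Y_0-\mu(a)\Delta)/\sqrt\Delta$. Define
$$w_i'=x_i+\tau(x_i-g_i(a))+\frac{\tau}{\sqrt\Delta}\beta_i^\Delta\cdot T-\frac{r^2\Delta}2\Big[\langle B_i,\Sigma-I\rangle+\varrho\,\nu_i(\operatorname{tr}\Sigma-R)\Big].$$
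If the true drift is $\mu(a)+e$, then Lemma C.1 gives
$$E[w_i']=x_i+\tau(x_i-g_i(a))+\tau\beta_i^\Delta\cdot e-\frac{r^2\Delta^2}2e^\intercal B_ie.$$
Taking $e=0$ gives the equality in (2). The gain from a deviation, divided by $\delta$, is
$$\tau(v_{ib}+\beta_i^\Delta\cdot e_{ib})-\frac{r^2\Delta^2}2e_{ib}^\intercal B_ie_{ib}.$$
For a tied deviation, both terms vanish. For any other deviation, the gain is at most $-c'\Delta^{9/5}+O(\Delta^2)$ for some $c'>0$. So the incentive constraints hold for small $\Delta$.

It remains to locate $w'$. All the following estimates are uniform over $x$ and the signal. The displacement $u=w'-x$ satisfies
$$u=r\sqrt\Delta\,\beta T+O(\Delta^{4/5})=O(\Delta^{2/5}).$$
Using $\lambda^\intercal\beta=0$ and $\lambda\cdot\nu=1$, we obtain
$$
\begin{aligned}
\psi(w')&=\lambda\cdot u+\tfrac12u^\intercal Hu\\
&=r\Delta\,\lambda\cdot(x-g(a))+\frac{r^2\Delta}2\Big[T^\intercal(\beta^\intercal H\beta-\bar B)T-\varrho|T|^2+\operatorname{tr}\bar B+\varrho R\Big]+O(\Delta^{6/5}).
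\end{aligned}
$$
The bracket is at most $\operatorname{tr}(\beta^\intercal H\beta)+(d+C_0)\varrho$. By (9), $\psi(w')<0$ for small $\Delta$. Since also $|u|<c$, the point $w'$ lies in the interior of the cap, and hence in $\operatorname{int}K$.

*Continuous time.* Starting from $x\in\mathcal X$, consider
$$dw_t=r(w_t-g(a))\,dt+r\beta\,dZ_t+\epsilon(I-\nu\lambda^\intercal)\,dZ_t'.\tag{19}$$
Here $\lambda=\nabla\psi(w_t)$, the pair $(a,\beta)$ is evaluated at $\lambda$, and $Z'$ is an $N$-dimensional Brownian motion independent of $Z$. Stop the process when it has moved a distance $c$, or at time one if that is earlier.

The gradient $\lambda$ depends only on the projection of $w_t$ onto $\nu^\perp$. This projection solves an autonomous equation with covariance at least $\epsilon^2I$. Extending its coefficients boundedly outside the projection of the cap, we obtain a weak solution from (F3). The remaining coordinate then solves a linear equation.

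By Itô's formula, $\psi(w_t)$ has no martingale part. By (9), its drift on the cap is at most $-r\kappa_0+\epsilon^2\operatorname{tr}(H)/2$. For small $\epsilon$, this drift is negative on the cap and just outside its curved surface. Hence $\psi(w_t)$ strictly decreases, and the process stops in the interior of the cap.

At that time, draw a new lottery over $\mathcal X$ with mean equal to the current position, and repeat. Only countably many starting points occur, so the stages can be concatenated measurably. The coefficients are bounded, so each stage lasts at least a fixed time with conditional probability at least $1/2$. The stages therefore do not accumulate.

The resulting process is bounded and solves (3) with $\beta_t\in P(a_t)$. The martingale $M$ collects the lotteries and the last term of (19). This is an equilibrium, and the initial lottery can have any mean in $\operatorname{int}K$. ∎

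## A.5 Proof of Theorem 2

Suppose that $r\notin\mathcal R$ and that $\mathcal V(r)$ has nonempty interior. The nested union $\bigcup_{r'>r}\mathcal V(r')$ is convex and has the same volume as $\mathcal V(r)$. So every compact subset of $\operatorname{int}\mathcal V(r)$ lies in $\operatorname{int}\mathcal V(r')$ for some $r'>r$.

Theorem 1 now gives $\operatorname{int}\mathcal V(r)\subseteq\mathcal E(r)\subseteq\mathcal V(r)$. It also shows that every closed Hausdorff limit of $\mathcal E_\Delta(r)$ equals $\mathcal V(r)$. Convergence follows from the Blaschke selection theorem.

Now let $N=2$, and suppose $\mathcal V(r)$ has empty interior. If it is empty, Theorem 1(i) gives the result. Otherwise it is a point or a segment, so its support function $h$ is linear near every $\lambda$ outside one line.

At such a $\lambda$, (7) holds with $X=\kappa I$ for every $\kappa>0$. Letting $\kappa\to0$ in (4) gives a profile $a$ with $0\in P(a)$ and $h(\lambda)\le\lambda\cdot g(a)$. This profile is a static Nash equilibrium.

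Hence $\mathcal V(r)$ lies in the convex hull of the pure static Nash payoffs. That hull is contained in $\mathcal E(r)$ and in every $\mathcal E_\Delta(r)$. Theorem 1(i) completes the proof. ∎

# B Enforceability along Hyperplanes

Let $\mathcal D_a$ be the set of $\lambda$ such that $\lambda^\intercal\beta=0$ for some $\beta\in P(a)$.

**Lemma B.1.** *There is a finite set $\mathcal N$ of linear forms on $\mathbb R^N$, including the coordinates, such that membership of $\lambda$ in each $\mathcal D_a$ depends only on the signs of $n(\lambda)$, $n\in\mathcal N$.*

*Proof.* We may assume that $P(a)$ is nonempty. Fix the signs of the coordinates of $\lambda$, allowing zero, and put $z_i=\lambda_i\beta_i$. The conditions on $\beta$ become $\sum_iz_i=0$, together with $z_i=0$ if $\lambda_i=0$ and
$$\operatorname{sign}(\lambda_i)\,(\lambda_iv_{ib}+z_i\cdot e_{ib})\le0\quad\text{for all }i,b.$$
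This is a homogeneous linear system in $(\lambda,z)$. Eliminating $z$ leaves finitely many homogeneous linear inequalities in $\lambda$. Collect their forms over all profiles and sign patterns. ∎

A *cell* is a maximal nonempty set on which all the signs in Lemma B.1 are constant. Each cell is a convex cone that is open in its span.

A *chain from $S$* is a sequence of distinct cells $S=S_0,\dots,S_q$, with $q\ge0$, each contained in the closure of the next. A profile $a$ is *adapted* to the chain if all its cells lie in $\mathcal D_a$.

Let $K$ be a compact convex subset of a subspace $L$. An *outer jet* of $K$ at $w\in K$ is a pair $(\lambda,H)$, with $\lambda\in L$ and $H$ positive definite on $L$, such that
$$\lambda\cdot u+\tfrac12u^\intercal Hu\le o(|u|^2)\quad\text{as }u\to0\text{ with }w+u\in K.$$
We extend $H$ by zero on $L^\perp$.

In the remaining lemmas, $S\ne\{0\}$ is a cell, $L$ is its span, and $\pi$ is the orthogonal projection onto $L$.

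**Lemma B.2.** *Let $W$ be $r$-viable, and let $(\lambda,H)$ be an outer jet of $\pi W$ at $w$, with $\lambda\in S$. For every chain from $S$, there are an adapted profile $a$ and $\beta\in P(a)$ satisfying $\lambda^\intercal\beta=0$ and (6).*

*Proof.* Let $C$ be a cell or all of $\mathbb R^N$, and let $\pi_C$ project onto its span. Say that $A'\subseteq A$ *suffices on* $C$ if every outer jet of $\pi_CW$ with $\lambda\in C$ satisfies (6) for some $a\in A'$ and $\beta\in P(a)$.

Condition (6) involves $\beta$ only through $\pi_C\beta$. The set $\pi_CP(a)$ is a polyhedron, and hence closed. We may therefore pass to limits in (6) whenever $\pi_C\beta$ stays bounded.

(a) *$A$ suffices on $\mathbb R^N$.* Given an outer jet at $w$, convexity shows that $w$ is the unique maximizer of $\lambda\cdot x$ over $W$. The maximizers for $\lambda+u$ are thus close to $w$ when $u$ is small. It follows that (7) holds with $p=w$ and $X=(H-\kappa I)^{-1}$, for all small $\kappa>0$. Apply viability and let $\kappa\to0$.

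(b) *If $A'$ suffices on $C'$, it suffices on every cell $C$ in the closure of $C'$.* Take an outer jet of $\pi_CW$ at $w$ with $\lambda\in C$. Fix $m\in C'$ and a small $\kappa>0$. Writing $u=\pi_Cx-w$, consider the function
$$\lambda\cdot u+\tfrac12u^\intercal(H-\kappa\pi_C)u+\varepsilon\,m\cdot x+\varepsilon^2|x|^2,\qquad x\in\pi_{C'}W.$$
The first two terms sum to at most $-\kappa|u|^2/4$ when $u$ is small. Hence, as $\varepsilon\to0$, the function has local maximizers $x_\varepsilon$ with $\pi_Cx_\varepsilon\to w$.

Its gradient and Hessian at $x_\varepsilon$ form an outer jet of $\pi_{C'}W$. The gradient is the sum of a point of $C$ tending to $\lambda$ and the point $\varepsilon(m+2\varepsilon x_\varepsilon)\in C'$. It therefore lies in $C'$. The Hessian dominates $H-\kappa\pi_C$. Apply the hypothesis, let $\varepsilon\to0$, and then let $\kappa\to0$.

(c) *If $A'$ suffices on a cell $C$, we may also require $\lambda^\intercal\beta=0$.* If $(\lambda,H)$ is an outer jet, so is $(\lambda,H+k\lambda\lambda^\intercal)$ for every $k>0$. To see this, note that $\lambda\cdot u\le0$. When $|\lambda\cdot u|\le|u|^{3/2}$, the added term is $o(|u|^2)$. Otherwise the linear term dominates all quadratic terms.

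Letting $k\to\infty$ in (6) gives $\lambda^\intercal\beta=0$. By Lemma B.1, the smaller set $\{a\in A':C\subseteq\mathcal D_a\}$ then suffices on $C$.

Starting from (a), apply (b) and (c) successively to $S_q,\dots,S_0$. ∎

**Lemma B.3.** *Let $\nu\in S$. For each chain $\mathbf S$ from $S$, suppose we are given an adapted profile $a^{\mathbf S}$ and $\beta^{\mathbf S}\in P(a^{\mathbf S})$ with $\nu^\intercal\beta^{\mathbf S}=0$. Then, on a neighborhood of $\nu$ in $\mathbb R^N$, there are Borel maps $\mathbf S(\lambda)$ and $\beta(\lambda)\in P(a^{\mathbf S(\lambda)})$ such that $\beta(\lambda)$ is bounded, $\lambda^\intercal\beta(\lambda)=0$, and*
$$\pi\big(\beta(\lambda)-\beta^{\mathbf S(\lambda)}\big)\to0\quad\text{as }\lambda\to\nu.$$

*Proof.* Fix a point $m_C$ in each cell $C$. Near $\nu$, the forms that do not vanish on $S$ keep their signs.

Suppose $\lambda$ lies in a cell $C\ne S$. Let $s$ be the smallest value of $n(\lambda)/n(m_C)$ among the forms that vanish on $S$ but not on $C$. Then $0<s=O(|\lambda-\nu|)$, and $\lambda-sm_C$ lies in a cell of lower dimension in the closure of $C$. After at most $N$ such subtractions, we reach a point of $S$ within $O(|\lambda-\nu|)$ of $\nu$. The cells visited form the chain $\mathbf S(\lambda)$.

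Choose a basis $f_l$ of $L$ so small that $\nu\pm f_l\in S$. The point we reached can be written as
$$\nu+\sum_lc_lf_l=\Big(1-\sum_l|c_l|\Big)\nu+\sum_l|c_l|\big(\nu+\operatorname{sign}(c_l)f_l\big).$$
Altogether,
$$\lambda=t_0\nu+\sum_mt_mm,\qquad t_0\to1,\quad 0\le t_m\to0.$$
Here the points $m$ come from a fixed finite set, and those used lie in cells of $\mathbf S(\lambda)$. The coefficients are Borel functions of $\lambda$.

Write $\mathbf S=\mathbf S(\lambda)$. Since $a^{\mathbf S}$ is adapted, we can fix $\beta^m\in P(a^{\mathbf S})$ with $m^\intercal\beta^m=0$. Define
$$\beta_i(\lambda)=\frac1{\lambda_i}\Big(t_0\nu_i\beta_i^{\mathbf S}+\sum_mt_mm_i\beta_i^m\Big)\quad\text{if }\lambda_i\neq0,$$
and $\beta_i(\lambda)=\beta_i^{\mathbf S}$ otherwise.

The points $\nu$ and $m$ lie in the closure of the cell of $\lambda$. So their $i$th coordinates either vanish or have the sign of $\lambda_i$. Each row is therefore a convex combination of finitely many fixed elements of $P_i(a^{\mathbf S})$. Summing over $i$ gives $\lambda^\intercal\beta(\lambda)=0$.

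For rows with $\nu_i\ne0$, we have $\beta_i(\lambda)-\beta_i^{\mathbf S}\to0$. If $\nu_i=0$, the $i$th coordinate vanishes on $L$, so that row does not affect $\pi\beta(\lambda)$. ∎

**Lemma B.4.** *Let $\nu\in S\subseteq\mathcal D_a$ and $\beta\in P(a)$. Let $H$ be symmetric and vanish on $L^\perp$. Then $\beta^\intercal H\beta=\sum_i\nu_iB_i$ for some symmetric matrices $B_i$ with $e^\intercal B_ie=0$ for all $e\in\mathcal T_i(a)$.*

*Proof.* Let $\mathcal I=\{i:\nu_i\ne0\}$, and take $e\in\bigcap_{i\in\mathcal I}\mathcal T_i(a)$. For $i\in\mathcal I$, the number $\beta_i\cdot e$ is the same for every matrix in $P(a)$.

Each $\lambda\in S$ is supported on $\mathcal I$, and satisfies $\lambda^\intercal\beta'=0$ for some $\beta'\in P(a)$. Hence $\lambda^\intercal\beta e=\lambda^\intercal\beta'e=0$. Thus $\beta e\in L^\perp$, and $\beta^\intercal H\beta e=0$.

By symmetry, the columns of $\beta^\intercal H\beta$ lie in $\sum_{i\in\mathcal I}\mathcal T_i(a)^\perp$. Write $\beta^\intercal H\beta=\sum_{i\in\mathcal I}G_i$, where the columns of $G_i$ lie in $\mathcal T_i(a)^\perp$. Take $B_i=(G_i+G_i^\intercal)/(2\nu_i)$ for $i\in\mathcal I$, and $B_i=0$ otherwise. ∎

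# C Bounded Statistics with Exact Gaussian Moments

Let $\mathcal M$ be the finite set of differences $\mu(a')-\mu(a)$, which includes zero.

**Lemma C.1.** *There is a constant $C_0$, depending only on $\mu$, with the following property. For all small $\Delta$, there are Borel functions $T$, $\Sigma$ and $R$ on $\mathbb R^d$, with values in vectors, symmetric matrices and scalars respectively, such that*
$$\sup|T|=O(\Delta^{-1/10}),\qquad\sup|\Sigma-TT^\intercal|=O(\Delta),\qquad\sup|R|\le C_0.$$
*Moreover, if $y\sim N(\sqrt\Delta\,e,I)$ with $e\in\mathcal M$, then*
$$E[T(y)]=\sqrt\Delta\,e,\qquad E[\Sigma(y)]=I+\Delta ee^\intercal,\qquad E[R(y)]=E[\operatorname{tr}\Sigma(y)].$$

*Proof.* All norms are taken with respect to the standard Gaussian measure. For $t\in[0,1]$ and each coordinate $l$, consider the ordinary differential equation
$$\prod_{e\in\mathcal M}\Big(\frac{d}{dy_l}-te_l\Big)u=0.$$
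Take the basis of solutions whose initial data at zero are the unit vectors. These solutions are continuous in $t$. By Gronwall's inequality, they grow at most exponentially in $y_l$, uniformly in $t$.

Their products over $l$ form a basis of a space $\mathcal S_t$, and this basis depends continuously on $t$ in $L^2$. By compactness of $[0,1]$ and of the unit sphere of coefficients, there is a constant $C$ with $\|u\|_2\le C\|u\|_1$ for all $t$ and all $u\in\mathcal S_t$.

For $f\in L^2$, the functional $u\mapsto E[fu]$ on $\mathcal S_t$ is therefore bounded by $C\|f\|_2\|u\|_1$. By the Hahn–Banach theorem, it is represented by a Borel function $f^\flat$ with $\sup|f^\flat|\le C\|f\|_2$. The space $\mathcal S_t$ contains the likelihood ratios $\exp(te\cdot y-t^2|e|^2/2)$. So $f$ and $f^\flat$ have the same mean under $N(te,I)$ for every $e\in\mathcal M$.

Take $t=\sqrt\Delta$, and let $\chi$ be the indicator of $\{|y|\le\Delta^{-1/10}\}$. Working entry by entry, set
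$$T=y\chi+\big(y(1-\chi)\big)^\flat,\qquad\Sigma=yy^\intercal\chi+\big(yy^\intercal(1-\chi)\big)^\flat,\qquad R=\big(|y|^2\big)^\flat.$$
The moment identities hold by construction. By Gaussian tail bounds, the corrections in $T$ and $\Sigma$ are uniformly smaller than any power of $\Delta$. The bound on $R$ holds with $C_0=C\big\||y|^2\big\|_2$. ∎
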